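\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\Vol}{{\rm Vol}}

\title[Brunn--Minkowski inequalities for nonlocal perimeters]{Brunn--Minkowski inequalities for nonlocal perimeters and chord integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_J(D)=\int \Vol(D\setminus(D+z))\,J(dz)$ be the nonlocal perimeter associated with a measure $J$ on $\R^d\setminus\{0\}$, $d\ge2$. Under the sole condition that $J$ integrates $\min\{1,|z|\}$, we prove that $P_J^{1/d}$ is concave on convex bodies with respect to Minkowski addition. In particular, the fractional $s$-perimeter satisfies the Brunn--Minkowski inequality with exponent $1/(d-s)$, with equality only for homothetic bodies.

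We then consider the chord integrals $I_q$ and the chord Minkowski problem of Lutwak, Xi, Yang and Zhang. We show that the Brunn--Minkowski inequality for $I_q$ holds, and that the solution of the problem is unique up to translation, for all $0<q\le d+2$. Both statements are false for $q\ge d+4$.

The proof rests on the derivative of the covariogram along rays, on Bonnesen's inequality, and on a reduction to the plane by Helly's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\K$ be the class of \textbf{convex bodies} in $\R^d$, that is, of compact convex sets with non-empty interior. For $D,L\in\K$ and $t\in[0,1]$ we write
\[
D_t:=(1-t)D+tL .
\]
The \textbf{covariogram} of $D$ and its increments at the origin are
\[
g_D(z):=\Vol(D\cap(D+z)),\qquad P_z(D):=g_D(0)-g_D(z),\qquad z\in\R^d .
\]
Given a non-zero Borel measure $J$ on $\R^d\setminus\{0\}$ such that
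\begin{equation}\label{levy}
\int\min\{1,|z|\}\,J(dz)<\infty,
\end{equation}
the \textbf{nonlocal perimeter} of $D$ is
\[
P_J(D):=\int P_z(D)\,J(dz),
\]
see e.g. \cite{CN,MRT}. The main example is $J(dz)=|z|^{-d-s}dz$ with $s\in(0,1)$. It gives the \textbf{fractional perimeter} of \cite{CRS},
\[
{\rm Per}_s(D):=\int_D\int_{\R^d\setminus D}\frac{dx\,dy}{|x-y|^{d+s}} .
\]

A related family comes from integral geometry. For $\theta\in S^{d-1}$ and $y\in\theta^\perp$, let $X_\theta D(y)$ be the length of $D\cap(y+\R\theta)$, and let $\omega_{d-1}$ be the surface area of $S^{d-1}$. The \textbf{chord integral} of order $q>0$ is
\[
I_q(D):=\frac1{\omega_{d-1}}\int_{S^{d-1}}d\theta\int_{\theta^\perp}X_\theta D(y)^q\,dy .
\]
It is homogeneous of degree $m:=d+q-1$. Up to constant factors, $I_q$ is the fractional perimeter ${\rm Per}_{1-q}$ if $q<1$, the volume if $q=1$, and the Riesz energy $\int_D\int_D|x-y|^{q-1-d}dx\,dy$ if $q>1$.

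Our aim is to decide whether these functionals satisfy a \textbf{Brunn--Minkowski inequality}. For chord integrals the question is whether
\begin{equation}\label{BMq}
I_q(D+L)^{1/m}\ge I_q(D)^{1/m}+I_q(L)^{1/m},\qquad D,L\in\K .
\end{equation}

Our starting point is the method used by Maini \cite{Maini} to compute asymptotic variances of random fields. A double integral over $D\times D$ is written in terms of $g_D$ and integrated by parts along each ray. The kernel is then tested against the bounded function $-\frac{d}{dl}g_D(l\theta)$. For power kernels this produces the expression
\begin{equation}\label{ray}
\frac1{\omega_{d-1}}\int_{S^{d-1}}d\theta\int_0^\infty\Big(-\frac{d}{dl}g_D(l\theta)\Big)\,l^{\alpha}\,dl=\frac{I_{\alpha+1}(D)}{\alpha+1},\qquad\alpha>-1,
\end{equation}
which covers the three regimes above at once. For convex bodies the identity \eqref{ray} is classical, see \cite{Matheron,GZ}. In \cite{Maini} the set is fixed and the kernel varies. Here we vary the set, and we use that in the plane $-\frac{d}{dl}g_D(l\theta)$ is the length of an interval which depends concavely on $D$.

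\subsection{Known cases, existing literature, motivating problem}\label{seclit}

Inequality \eqref{BMq} is classical in the following cases.
\begin{itemize}
\item For $q=1$ and $q=d+1$, $I_q$ is a multiple of $\Vol$ and of $\Vol^2$ respectively. Then \eqref{BMq} is the usual Brunn--Minkowski inequality.
\item As $q\to0$, $I_q$ tends to a multiple of the surface area. The limit of \eqref{BMq} is a consequence of the Alexandrov--Fenchel inequality, see \cite[Chapter 7]{Schneider}.
\end{itemize}

The \textbf{motivating problem} is due to Lutwak, Xi, Yang and Zhang \cite{LXYZ}. For $q>0$ and $D\in\K$ they constructed a finite measure $F_q(D,\cdot)$ on $S^{d-1}$, called the \textbf{chord measure}. It is absolutely continuous with respect to the surface area measure of $D$, and
\begin{equation}\label{variation}
\lim_{\varepsilon\to0^+}\frac{I_q(D+\varepsilon L)-I_q(D)}{\varepsilon}=\int_{S^{d-1}}h_L\,dF_q(D,\cdot)
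\end{equation}
for every compact convex set $L$ with support function $h_L$. The \textbf{chord Minkowski problem} asks to recover $D$ from $F_q(D,\cdot)$. Existence is settled in \cite{LXYZ}: a finite measure is a chord measure if and only if it has its centroid at the origin and is not concentrated on a closed hemisphere. Further existence results for the $L_p$ version of the problem are in \cite{XYZZ,GXZ}, and examples of non-uniqueness for negative $p$ are in \cite{Li}. To the best of our knowledge, uniqueness in the chord Minkowski problem has remained open outside the classical cases, and so has \eqref{BMq}.

The closest earlier result that we know is the Brunn--Minkowski inequality for dual quermassintegrals of symmetric convex bodies, proved by Sadovsky and Zhang \cite{SZ} after work of Cordero-Erausquin and Rotem \cite{CER}. We will see that, applied to the level sets of $g_D$, it yields \eqref{BMq} for $1<q\le d+1$ with little further effort. A Brunn--Minkowski inequality for a different nonlocal quantity, the $1$-Riesz capacity, is proved in \cite{NR}.

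The \textbf{fractional range} $0<q<1$ is the main difficulty. There $g_D$ enters through the difference $g_D(0)-g_D(z)$, so lower bounds on $g_{D_t}$ go in the wrong direction. Each single term $P_z^{1/d}$ is concave, but concavity of the $d$-th root is not preserved by sums. Moreover, any proof must contain the inequality for the surface area as a limit.

\subsection{Main results}
Our first theorem requires no symmetry, monotonicity or homogeneity of $J$.

\begin{theorem}\label{main}
Let $D,L\in\K$ and $t\in(0,1)$. There exists $\tau\in(0,1)$ such that
\begin{equation}\label{common}
P_z(D_t)\ge\frac{(1-t)^d}{(1-\tau)^{d-1}}\,P_z(D)+\frac{t^d}{\tau^{d-1}}\,P_z(L)\qquad\text{for all }z\in\R^d .
\end{equation}
Consequently, for every $J$ satisfying \eqref{levy},
\begin{equation}\label{BMJ}
P_J(D_t)^{1/d}\ge(1-t)\,P_J(D)^{1/d}+t\,P_J(L)^{1/d}.
\end{equation}
If in addition $J$ charges every non-empty open set, then $P_J(D_t)=P_J(D)^{1-t}P_J(L)^t$ if and only if $L$ is a translate of $D$.
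\end{theorem}

\begin{theorem}\label{chord}
Inequality \eqref{BMq} holds for $0<q\le d+2$, with equality if and only if $D$ and $L$ are homothetic. In particular, for all $s\in(0,1)$ and $D,L\in\K$,
\[
{\rm Per}_s(D+L)^{\frac1{d-s}}\ge{\rm Per}_s(D)^{\frac1{d-s}}+{\rm Per}_s(L)^{\frac1{d-s}} .
\]
For every $q\ge d+4$, \eqref{BMq} fails for a pair of boxes.
\end{theorem}

\begin{theorem}\label{unique}
Let $0<q\le d+2$ and $D,L\in\K$. If $F_q(D,\cdot)=F_q(L,\cdot)$, then $L$ is a translate of $D$. For every $q\ge d+4$ there are two non-homothetic boxes with the same chord measure.
\end{theorem}

\begin{remark}\textbf{(Sharpness of Theorem \ref{main})}
The exponent $1/d$ cannot be increased for general $J$, because $P_z(D)=\Vol(D)$ when $|z|$ is large. Convexity cannot be dropped either. Let $L=[0,1]^d$, and let $D$ be the union of $\partial L$ and of the black cells of a fine checkerboard in $L$. Then $D+L=2L$, while ${\rm Per}_s(D)$ is as large as we wish.
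\end{remark}

\begin{remark}\textbf{(The remaining values of $q$)}
Our results do not decide the range $d+2<q<d+4$. For $q=d+3$, $I_q$ is proportional to the product of the volume and the polar moment of inertia about the centroid. This single value falls under a concavity theorem of Hadwiger \cite{Hadwiger}, which we do not use.
\end{remark}

\subsection{Plan of the paper}
Section \ref{secprel} collects facts on covariograms, the classical inequalities that we need, and a lemma of Helly type. Theorem \ref{main} is proved in Section \ref{secmain}. Section \ref{secchord} contains the proof of Theorem \ref{chord} and some examples. Section \ref{secmink} deals with the chord Minkowski problem.

\section{Preliminaries for the proof of Theorem \ref{main}}\label{secprel}

\subsection{Classical inequalities}
We refer to \cite{Gardner,Schneider} for background. The Brunn--Minkowski inequality states that $\Vol(D_t)^{1/d}$ is concave in $t$. In particular
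\begin{equation}\label{BMmult}
\Vol(D_t)\ge\Vol(D)^{1-t}\Vol(L)^t .
\end{equation}
For $D,L\in\K$ and $t\in(0,1)$, equality holds in \eqref{BMmult} if and only if $L$ is a translate of $D$. We need two functional forms.

\begin{theorem}\label{BBL}
Let $t\in(0,1)$ and let $f_0,f_1,f\ge0$ be integrable functions on $\R^k$ with positive integrals.
\begin{enumerate}
\item[(i)] (Borell \cite{Borell}, Brascamp--Lieb \cite{BL}.) Suppose that
\[
f((1-t)x+ty)^{1/2}\ge(1-t)f_0(x)^{1/2}+tf_1(y)^{1/2}
\]
whenever $f_0(x)f_1(y)>0$. Then
\[
\Big(\int f\Big)^{\frac1{k+2}}\ge(1-t)\Big(\int f_0\Big)^{\frac1{k+2}}+t\Big(\int f_1\Big)^{\frac1{k+2}} .
\]
\item[(ii)] (Pr\'ekopa--Leindler; Dubuc \cite{Dubuc} for the equality case.) Suppose that $\int f_0=\int f_1$ and that $f((1-t)x+ty)\ge f_0(x)^{1-t}f_1(y)^t$ for all $x,y$. Then $\int f\ge\int f_0$. If equality holds, there is $b\in\R^k$ such that $f_0(x)=f(x+tb)$ and $f_1(x)=f(x-(1-t)b)$ for almost every $x$.
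\end{enumerate}
\end{theorem}

For planar convex bodies $E,F$, the mixed area $V(E,F)$ is defined by
\[
\Vol(aE+bF)=a^2\Vol(E)+2ab\,V(E,F)+b^2\Vol(F),\qquad a,b\ge0 .
\]
Let $r(F,E)$ be the largest $\rho$ such that $F$ contains a translate of $\rho E$. Let $R(F,E)$ be the smallest $\rho$ such that $F$ is contained in a translate of $\rho E$. The following inequality goes back to Bonnesen and Blaschke; see e.g. \cite[Lemma 4.1]{BLYZ}.

\begin{theorem}\label{bonnesen}
If $r(F,E)\le\rho\le R(F,E)$, then $2V(E,F)\ge\rho\,\Vol(E)+\rho^{-1}\Vol(F)$.
\end{theorem}

\subsection{Covariograms}
We write $D|\theta^\perp$ for the orthogonal projection of $D$ on $\theta^\perp$. For $r>0$ we set
\[
W_D(\theta,r):=\{y\in\theta^\perp:X_\theta D(y)\ge r\} .
\]
This set is non-empty if and only if $r\theta\in D-D$. The following facts are standard, see \cite{Matheron,Galerne}.

\begin{proposition}\label{cov}
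Let $D,L\in\K$, $t\in[0,1]$, $\theta\in S^{d-1}$, $l>0$ and $z=l\theta$.
\begin{enumerate}
\item[(i)] We have $g_D(z)=\int_{\theta^\perp}(X_\theta D-l)_+$ and
\[
P_z(D)=\int_{\theta^\perp}\min\{X_\theta D,l\}=\int_0^l\Vol_{d-1}(W_D(\theta,r))\,dr .
\]
Thus $-\frac{d}{dr}g_D(r\theta)=\Vol_{d-1}(W_D(\theta,r))$ for almost every $r>0$.
\item[(ii)] The function $g_D$ is even and continuous, it vanishes outside $D-D$, and $\int g_D=\Vol(D)^2$. Moreover $0<P_z(D)\le c_D\min\{1,|z|\}$, so that $0<P_J(D)<\infty$.
\item[(iii)] If $L$ contains a translate of $\rho D$ with $\rho\ge1$, then $P_z(L)\ge\rho^{d-1}P_z(D)$.
\item[(iv)] For $r>0$, $W_{D_t}(\theta,r)\supseteq(1-t)W_D(\theta,r)+tW_L(\theta,r)$.
\item[(v)] The function $t\mapsto P_z(D_t)^{1/d}$ is continuous and concave on $[0,1]$.
\item[(vi)] For $z',z''\in\R^d$ and $t\in(0,1)$, $g_{D_t}((1-t)z'+tz'')\ge g_D(z')^{1-t}g_L(z'')^t$.
\end{enumerate}
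\end{proposition}

\begin{proof}
A segment of length $X$ parallel to $\theta$ overlaps its translate by $l\theta$ in a length $(X-l)_+$. This gives (i) by Fubini's theorem. Item (ii) follows from (i) and from $g_D=\mathbf 1_D*\mathbf 1_{-D}$. By (i), $P_z$ is translation invariant and monotone under inclusion, and $P_z(\rho D)=\rho^{d-1}\int\min\{\rho X_\theta D,l\}$. This proves (iii).

A Minkowski combination of parallel chords of $D$ and $L$ lies in a chord of $D_t$. Hence
\begin{equation}\label{chordconc}
X_\theta D_t((1-t)y+ty')\ge(1-t)X_\theta D(y)+tX_\theta L(y'),\qquad y\in D|\theta^\perp,\ y'\in L|\theta^\perp,
\end{equation}
which implies (iv). The convex body
\[
\widetilde D:=\{(y,r):y\in D|\theta^\perp,\ 0\le r\le\min\{X_\theta D(y),l\}\}
\]
has volume $P_z(D)$, and \eqref{chordconc} shows that $\widetilde{D_t}\supseteq(1-t)\widetilde D+t\widetilde L$. The Brunn--Minkowski inequality, applied on every subinterval of $[0,1]$, gives the concavity in (v). Continuity follows from that of $t\mapsto\mathbf 1_{D_t}$ in $L^1$. Finally, (vi) follows from \eqref{BMmult} and the inclusion
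\[
D_t\cap(D_t+(1-t)z'+tz'')\supseteq(1-t)\big(D\cap(D+z')\big)+t\big(L\cap(L+z'')\big).\qedhere
\]
\end{proof}

Integrating (i) against powers of $l$ gives \eqref{ray}, as well as
\begin{equation}\label{regimes}
\omega_{d-1}I_q(D)=
\begin{cases}
q(1-q)\,{\rm Per}_{1-q}(D)&\text{if }0<q<1,\\[2pt]
q(q-1)\int_{\R^d}g_D(z)\,|z|^{q-1-d}dz&\text{if }q>1 .
\end{cases}
\end{equation}

\subsection{A lemma of Helly type}
Fix $t\in(0,1)$ and put
\[
a(\tau):=\frac{(1-t)^d}{(1-\tau)^{d-1}},\qquad b(\tau):=\frac{t^d}{\tau^{d-1}},\qquad\tau\in(0,1).
\]
By H\"older's inequality and its equality case, for all $A,B>0$,
\begin{equation}\label{radon}
\min_{\tau\in(0,1)}\big(a(\tau)A+b(\tau)B\big)=\big((1-t)A^{1/d}+tB^{1/d}\big)^d .
\end{equation}
The next lemma reduces sums of arbitrarily many terms to sums of two. Its proof follows the pattern of the argument of Chudnovsky and Seymour \cite{CS} showing that pairwise compatible real-rooted polynomials are compatible.

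\begin{lemma}\label{helly}
Let $(A_i,B_i,M_i)_{i\in\mathcal I}$ be any family of triples of positive numbers. Assume that, for all $i,j\in\mathcal I$ and $w,w'>0$,
\begin{equation}\label{pair}
(wM_i+w'M_j)^{1/d}\ge(1-t)(wA_i+w'A_j)^{1/d}+t(wB_i+w'B_j)^{1/d} .
\end{equation}
Then there is $\tau\in(0,1)$ such that $M_i\ge a(\tau)A_i+b(\tau)B_i$ for all $i\in\mathcal I$.
\end{lemma}

\begin{proof}
The function $\psi_i:=aA_i+bB_i-M_i$ is smooth and convex on $(0,1)$, and tends to $+\infty$ at both ends. By \eqref{radon}, assumption \eqref{pair} says that $\min(w\psi_i+w'\psi_j)\le0$. Taking $i=j$, we see that $\Gamma_i:=\{\psi_i\le0\}$ is a non-empty compact interval.

Suppose that $\Gamma_i$ lies strictly to the left of $\Gamma_j$, and take $\tau_0$ strictly between them. Then $\psi_i(\tau_0)>0$ and $\psi_j(\tau_0)>0$, and by convexity $\psi_i'(\tau_0)>0>\psi_j'(\tau_0)$. Choose $w=-\psi_j'(\tau_0)$ and $w'=\psi_i'(\tau_0)$. The convex function $w\psi_i+w'\psi_j$ has a critical point at $\tau_0$, so its minimum is positive. This is a contradiction.

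Therefore the intervals $\Gamma_i$ intersect pairwise, and $\tau:=\sup_i\min\Gamma_i$ belongs to all of them.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove \eqref{BMJ} for measures with two atoms,
\[
J=w_1\delta_{z_1}+w_2\delta_{z_2},\qquad w_1,w_2>0,\quad z_i=l_i\theta_i\neq0 .
\]
This takes Steps 1--3 for $d=2$ and Step 4 for $d\ge3$. Steps 5 and 6 treat general $J$.

\medskip\noindent\textbf{Step 1. A dichotomy in the plane.}
Let $d=2$. For $t\in[0,1]$ put $f_i(t):=P_{z_i}(D_t)$ and $f:=w_1f_1+w_2f_2$. We must show that $\sqrt f$ is concave. The set
\[
T_i:=\{t\in[0,1]:z_i\in D_t-D_t\}
\]
is a closed interval, possibly empty, because the support function of $D_t-D_t$ is affine in $t$.

For $t\notin T_i$ we have $f_i(t)=\Vol(D_t)$. For $t\in T_i$ and $0<r\le l_i$, the set $W_{D_t}(\theta_i,r)$ is a non-empty interval of the line $\theta_i^\perp$. Lengths of non-empty intervals add under Minkowski addition. So, by Proposition \ref{cov}(iv), the length of $W_{D_t}(\theta_i,r)$ is concave in $t\in T_i$. Integrating over $r\in(0,l_i]$ and using Proposition \ref{cov}(i), we find that $f_i$ itself is concave on $T_i$.

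The endpoints of $T_1$ and $T_2$ divide $[0,1]$ into finitely many closed intervals. On each such interval $T$, by continuity,
\begin{equation}\label{split}
f(t)=C(D_t)+\kappa\,\Vol(D_t),\qquad C:=\sum_{i:\,T\subseteq T_i}w_iP_{z_i},\quad\kappa:=\sum_{i:\,T\not\subseteq T_i}w_i,
\end{equation}
and $t\mapsto C(D_t)$ is concave on $T$.

\medskip\noindent\textbf{Step 2. Concavity of $\sqrt f$ on each interval $T$.}
Let $t_0,t_1\in T$, $E:=D_{t_0}$ and $F:=D_{t_1}$. Let $\rho$ be the point of $[r(F,E),R(F,E)]$ closest to $1$. We claim that
\begin{equation}\label{Cineq}
C(E)+C(F)\ge\rho\,C(E)+\rho^{-1}C(F).
\end{equation}
The difference of the two sides is $(1-\rho^{-1})(C(F)-\rho\,C(E))$, which vanishes if $\rho=1$.
\begin{itemize}
\item If $\rho>1$, then $\rho=r(F,E)$, so $F$ contains a translate of $\rho E$. Proposition \ref{cov}(iii) gives $C(F)\ge\rho\,C(E)$.
\item If $\rho<1$, then $\rho=R(F,E)$, so $E$ contains a translate of $\rho^{-1}F$. Proposition \ref{cov}(iii) gives $C(F)\le\rho\,C(E)$.
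\end{itemize}
In both cases the difference is non-negative, which proves \eqref{Cineq}. Together with Theorem \ref{bonnesen} and \eqref{split}, this yields
\[
C(E)+C(F)+2\kappa V(E,F)\ge\rho f(t_0)+\rho^{-1}f(t_1)\ge2\sqrt{f(t_0)f(t_1)} .
\]
Now let $\lambda\in[0,1]$ and $t=(1-\lambda)t_0+\lambda t_1$, so that $D_t=(1-\lambda)E+\lambda F$. By the concavity of $t\mapsto C(D_t)$ on $T$,
\begin{align*}
f(t)&\ge(1-\lambda)C(E)+\lambda C(F)+\kappa\,\Vol((1-\lambda)E+\lambda F)\\
&=(1-\lambda)^2f(t_0)+\lambda^2f(t_1)+\lambda(1-\lambda)\big(C(E)+C(F)+2\kappa V(E,F)\big)\\
&\ge\big((1-\lambda)\sqrt{f(t_0)}+\lambda\sqrt{f(t_1)}\big)^2 .
\end{align*}

\medskip\noindent\textbf{Step 3. The division points.}
By Proposition \ref{cov}(v), each $\sqrt{f_i}$ is continuous and concave on the whole of $[0,1]$. Hence at every $t\in(0,1)$ the function $f_i$ has finite one-sided derivatives, with $f_i'(t-)\ge f_i'(t+)$. The same then holds for $f$ and, since $f>0$, for $\sqrt f$. A continuous, piecewise concave function with this property is concave. This proves \eqref{BMJ} for two atoms when $d=2$.

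\medskip\noindent\textbf{Step 4. Two atoms in dimension $d\ge3$.}
Let $H$ be a two-dimensional subspace containing $z_1$ and $z_2$. For $y\in H^\perp$ let $D^y:=(D-y)\cap H$ and $\varphi_D(y):=P_J(D^y)$, where $P_J$ is computed in the plane $H$. Translations by $z_1$ and $z_2$ preserve the planes parallel to $H$, so Fubini's theorem gives
\[
P_J(D)=\int_{H^\perp}\varphi_D(y)\,dy .
\]
If $\varphi_D(y)\varphi_L(y')>0$, then $D^y$ and $L^{y'}$ are convex bodies of $H$, and
\[
(D_t)^{(1-t)y+ty'}\supseteq(1-t)D^y+tL^{y'} .
\]
By monotonicity and the planar case,
\[
\varphi_{D_t}((1-t)y+ty')^{1/2}\ge(1-t)\varphi_D(y)^{1/2}+t\varphi_L(y')^{1/2} .
\]
Theorem \ref{BBL}(i) with $k=d-2$ now gives \eqref{BMJ} for two atoms.

\medskip\noindent\textbf{Step 5. General $J$.}
Fix $t\in(0,1)$ and consider the triples $(P_z(D),P_z(L),P_z(D_t))$, indexed by $z\neq0$. The previous steps verify \eqref{pair}, so Lemma \ref{helly} gives \eqref{common}; the case $z=0$ is trivial. Integrating \eqref{common} against $J$ we obtain
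\begin{equation}\label{integrated}
P_J(D_t)\ge a(\tau)P_J(D)+b(\tau)P_J(L),
\end{equation}
and \eqref{BMJ} follows from \eqref{radon}.

\medskip\noindent\textbf{Step 6. Equality.}
Translates clearly give equality. Conversely, assume that $J$ charges every non-empty open set and that $P_J(D_t)=P_J(D)^{1-t}P_J(L)^t$. By \eqref{BMJ} and the equality case of the arithmetic--geometric mean inequality, $P_J(D)=P_J(L)=P_J(D_t)$.

Write $a=a(\tau)$ and $b=b(\tau)$. Then \eqref{integrated} gives $a+b\le1$, while \eqref{radon} gives $a+b\ge1$. So $a+b=1$ and \eqref{integrated} is an equality. Thus \eqref{common} is an equality for $J$-almost every $z$, and by continuity for every $z$. Taking $|z|$ large we get
\[
\Vol(D_t)=a\,\Vol(D)+b\,\Vol(L),
\]
and hence $g_{D_t}=a\,g_D+b\,g_L$. Integration over $\R^d$ gives
\[
\Vol(D_t)^2=a\,\Vol(D)^2+b\,\Vol(L)^2 .
\]
Since $a,b>0$ and $a+b=1$, strict convexity of the square forces $\Vol(D)=\Vol(L)=\Vol(D_t)$. Equality therefore holds in \eqref{BMmult}, and $L$ is a translate of $D$.
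\end{proof}

\section{Chord integrals}\label{secchord}

We now prove Theorem \ref{chord}. For $0<q\le d+2$ it suffices to show that, for $t\in(0,1)$,
\begin{equation}\label{normalized}
I_q(D)=I_q(L)\quad\Longrightarrow\quad I_q(D_t)\ge I_q(D),\ \text{ with equality only for translates.}
\end{equation}
Indeed, for arbitrary $D,L$ put $u=I_q(D)^{1/m}$, $v=I_q(L)^{1/m}$ and $t=v/(u+v)$. Then
\[
D+L=(u+v)\Big((1-t)\frac Du+t\,\frac Lv\Big),
\]
and \eqref{normalized} for $D/u$ and $L/v$ gives \eqref{BMq}, with equality only for homothetic bodies. Conversely, homothetic bodies give equality by homogeneity.

\subsection{The fractional case}
For $0<q<1$, \eqref{normalized} follows from \eqref{regimes} and Theorem \ref{main} with $J(dz)=|z|^{q-1-d}dz$. For $q=1$ it is \eqref{BMmult}.

\begin{example}\textbf{(Anisotropic fractional perimeters.)}
Rotation invariance played no role above. Let $\|\cdot\|$ be any norm, $s\in(0,1)$ and $J(dz)=\|z\|^{-d-s}dz$. Then $P_J$ is the anisotropic fractional perimeter of Ludwig \cite{Ludwig}. The same normalization shows that $P_J^{1/(d-s)}$ is superadditive on $\K$, with equality exactly for homothetic bodies.
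\end{example}

\begin{example}\textbf{(Number variance of repulsive point processes.)}
Consider a stationary point process on $\R^d$ with intensity $\lambda>0$ and two-point correlation function $\lambda^2-j(x-y)$, where $j\ge0$. Stationary determinantal processes with Hermitian kernel are of this type. The number $N(D)$ of points in $D$ satisfies
\[
{\rm Var}\,N(D)=\lambda\Vol(D)-\int g_D(z)j(z)\,dz .
\]
Non-negativity of the variance on large balls forces $\int j\le\lambda$. Given $D$, $L$ and $t$, take $|z_0|$ large and $J:=j(z)\,dz+(\lambda-\int j)\,\delta_{z_0}$. Then the number variance equals $P_J$ on $D$, $L$ and $D_t$. By Theorem \ref{main}, $({\rm Var}\,N(D))^{1/d}$ is a concave function of the convex window $D$.
\end{example}

\subsection{The Riesz case}
Let $1<q\le d+2$, $\alpha:=q-1$ and $\nu_\alpha(dz):=|z|^{\alpha-d}dz$.

\begin{lemma}\label{dual}
Let $0<\alpha\le d+1$, $t\in(0,1)$, and let $M,N\in\K$ be symmetric about the origin. Then $M_t:=(1-t)M+tN$ satisfies
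\[
\nu_\alpha(M_t)^{1/\alpha}\ge(1-t)\nu_\alpha(M)^{1/\alpha}+t\nu_\alpha(N)^{1/\alpha}.
\]
\end{lemma}

\begin{proof}
For $0<\alpha\le d$ this is the theorem of Sadovsky and Zhang \cite{SZ}; see also \cite{CER}. Let $\gamma:=\alpha-d\in(0,1]$. We use the classical device of matching caps of equal volume. Both sides of the inequality are homogeneous of degree one in the bodies, so after rescaling $M$ and $N$ and changing $t$ we may assume that $\Vol(M)=\Vol(N)$.

Fix $\theta\in S^{d-1}$. For $0<v\le\Vol(M)/2$ define $x_M(v)\ge0$ by
\[
\Vol(M\cap\{z:\langle z,\theta\rangle\ge x_M(v)\})=v .
\]
By symmetry, $\int_M|\langle z,\theta\rangle|^\gamma dz=2\int_0^{\Vol(M)/2}x_M(v)^\gamma dv$. Inequality \eqref{BMmult}, applied to the bodies and to their caps of volume $v$, gives
\[
\Vol(M_t)\ge\Vol(M),\qquad x_{M_t}(v)\ge(1-t)x_M(v)+tx_N(v).
\]
Since $x\mapsto x^\gamma$ is increasing and concave,
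\[
\int_{M_t}|\langle z,\theta\rangle|^\gamma dz\ge(1-t)\int_M|\langle z,\theta\rangle|^\gamma dz+t\int_N|\langle z,\theta\rangle|^\gamma dz .
\]
Averaging over $\theta$ gives $\nu_\alpha(M_t)\ge(1-t)\nu_\alpha(M)+t\nu_\alpha(N)$. The claim follows because $x\mapsto x^{1/\alpha}$ is concave.
\end{proof}

We now apply the Pr\'ekopa--Leindler inequality to level sets, in the manner of Ball \cite{Ball}. For $u\in\R$ put
\[
M_D(u):=\{z:g_D(z)\ge e^u\},\qquad\varphi_D(u):=e^u\nu_\alpha(M_D(u)).
\]
By Proposition \ref{cov}(ii) and (vi), $M_D(u)$ is a symmetric convex body if $u<\log\Vol(D)$, and a null set otherwise. This holds whether or not $D$ is symmetric. By \eqref{regimes},
\[
\int_\R\varphi_D(u)\,du=\int g_D\,d\nu_\alpha=\frac{\omega_{d-1}}{q(q-1)}\,I_q(D).
\]
Proposition \ref{cov}(vi) gives $M_{D_t}((1-t)u+tu')\supseteq(1-t)M_D(u)+tM_L(u')$. Hence, by Lemma \ref{dual} and the arithmetic--geometric mean inequality,
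\[
\varphi_{D_t}((1-t)u+tu')\ge\varphi_D(u)^{1-t}\varphi_L(u')^t,\qquad u,u'\in\R .
\]
Theorem \ref{BBL}(ii) yields the inequality in \eqref{normalized}.

In case of equality, there is $b\in\R$ with $\varphi_D=\varphi_{D_t}(\cdot+tb)$ and $\varphi_L=\varphi_{D_t}(\cdot-(1-t)b)$ almost everywhere. Comparing the right endpoints of the supports, we get
\[
\log\Vol(D_t)=\log\Vol(D)+tb=\log\Vol(L)-(1-t)b .
\]
So equality holds in \eqref{BMmult}, and $L$ is a translate of $D$. This proves \eqref{normalized} for $1<q\le d+2$.

\begin{example}\textbf{(Asymptotic variances of random fields.)}
Let $(A_x)_{x\in\R^d}$ be a measurable, weakly stationary field with radial covariance function $K$. Suppose that $w_T:=\int_{|z|\le T}K(z)\,dz$ is regularly varying with index $\alpha\in(-1,d]$. By \cite[Theorem 1]{Maini}, the normalized variance $T^{-d}w_T^{-1}{\rm Var}(\int_{TD}A_x\,dx)$ converges to \eqref{ray} as $T\to\infty$. Hence, for every admissible $\alpha$, the limit raised to the power $1/(d+\alpha)$ is a concave function of $D\in\K$.
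\end{example}

\subsection{The case of large exponents}\label{seclarge}
Let $q\ge d+4$ and $\gamma:=q-1-d\ge3$. For $a\in(0,\infty)^d$ let $B_a:=\prod_i[0,a_i]$. By \eqref{regimes},
\begin{equation}\label{box}
\Phi(a):=I_q(B_a)=\frac{q(q-1)}{\omega_{d-1}}\prod_{i=1}^da_i^2\;\E\Big[\Big(\sum_{i=1}^da_i^2Z_i^2\Big)^{\gamma/2}\Big],
\end{equation}
where $Z_1,\dots,Z_d$ are independent with density $(1-|x|)_+$. Put $a(t):=(1+t,1-t,\varepsilon,\dots,\varepsilon)$. We claim that, for suitable small $t,\varepsilon>0$,
\begin{equation}\label{fail}
\Phi(a(t))=\Phi(a(-t))>\Phi(a(0)).
\end{equation}
This contradicts \eqref{BMq}, because $B_{a(0)}=\frac12(B_{a(t)}+B_{a(-t)})$.

The equality in \eqref{fail} holds by symmetry. Let $R^2:=Z_1^2+Z_2^2$ and $Y:=(Z_1^2-Z_2^2)/R^2$. As $\varepsilon\to0$, $\varepsilon^{-2(d-2)}\Phi(a(t))$ converges to a fixed positive multiple of the even function
\[
G(t):=(1-t^2)^2\,\E\big[R^\gamma(1+2tY+t^2)^{\gamma/2}\big].
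\]
So it is enough to check that
\[
G''(0)=\E\big[R^\gamma\big(\gamma-4+\gamma(\gamma-2)Y^2\big)\big]>0 .
\]
This is clear for $\gamma\ge4$. For $3\le\gamma<4$ we have $G''(0)\ge\E[R^\gamma(3Y^2-1)]$. By symmetry we may integrate over $Z_1=x$, $Z_2=vx$ with $x,v\in[0,1]$. The integral in $x$ is explicit, and we obtain
\[
\E[R^\gamma(3Y^2-1)]=\frac{16}{(\gamma+2)(\gamma+3)}\int_0^1h(v)\,(1+v^2)^{\frac\gamma2-2}\,dv,
\]
where
\[
h(v):=(1-4v^2+v^4)(1-cv),\qquad c:=\frac{\gamma+2}{\gamma+4}\in\Big[\frac57,\frac34\Big).
\]
On $[0,1]$ the function $h$ changes sign once, from positive to negative, at a point $v_0$. The factor $(1+v^2)^{\gamma/2-2}$ is decreasing. The last integral is therefore at least
\[
(1+v_0^2)^{\frac\gamma2-2}\int_0^1h(v)\,dv=(1+v_0^2)^{\frac\gamma2-2}\Big(\frac c3-\frac2{15}\Big)>0 .
\]
This proves \eqref{fail} and completes the proof of Theorem \ref{chord}.

\section{The chord Minkowski problem}\label{secmink}

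The passage from a Brunn--Minkowski inequality to uniqueness follows Minkowski's classical argument, see \cite[Chapter 8]{Schneider}. Taking $L=D$ in \eqref{variation} gives $\int h_D\,dF_q(D,\cdot)=mI_q(D)$.

\begin{proposition}\label{mink}
Let $0<q\le d+2$ and $D,L\in\K$. Then
\[
\frac1m\int_{S^{d-1}}h_L\,dF_q(D,\cdot)\ge I_q(D)^{1-\frac1m}I_q(L)^{\frac1m},
\]
with equality if and only if $D$ and $L$ are homothetic.
\end{proposition}

\begin{proof}
By Theorem \ref{chord}, the function
\[
\psi(\varepsilon):=I_q(D+\varepsilon L)^{1/m}-I_q(D)^{1/m}-\varepsilon I_q(L)^{1/m}
\]
is concave and non-negative on $[0,\infty)$, and $\psi(0)=0$. Hence $\psi'(0+)\ge0$, which by \eqref{variation} is the stated inequality. Moreover, $\psi'(0+)=0$ if and only if $\psi$ vanishes identically. By Theorem \ref{chord}, this happens exactly when $D$ and $L$ are homothetic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
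Let $0<q\le d+2$ and $F_q(D,\cdot)=F_q(L,\cdot)$. Proposition \ref{mink} gives
\[
I_q(L)=\frac1m\int h_L\,dF_q(D,\cdot)\ge I_q(D)^{1-\frac1m}I_q(L)^{\frac1m}.
\]
Since $m>1$, we get $I_q(L)\ge I_q(D)$, and by symmetry $I_q(L)=I_q(D)$. So equality holds in Proposition \ref{mink}. The two bodies are homothetic and have the same chord integral, hence they are translates.

Now let $q\ge d+4$, and keep the notation of Section \ref{seclarge}. By \eqref{box}, $\Phi$ is $C^1$ on $(0,\infty)^d$ with positive partial derivatives, and it extends continuously by zero to the boundary. The measure $F_q(B_a,\cdot)$ is concentrated on the facet normals $\pm e_1,\dots,\pm e_d$. Formula \eqref{variation} with $L=[0,\pm e_i]$ gives
\[
F_q(B_a,\{\pm e_i\})=\partial_i\Phi(a)
\]
for each choice of sign. Thus two boxes have the same chord measure as soon as $\nabla\Phi$ takes the same value at their side lengths.

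Choose $t,\varepsilon$ as in \eqref{fail}, and put $a^0:=a(0)$ and $\mu:=\nabla\Phi(a^0)$. By symmetry $\mu_1=\mu_2$, so $a(t)$ belongs to the simplex
\[
\Sigma:=\{a\in[0,\infty)^d:\langle\mu,a\rangle=\langle\mu,a^0\rangle\}.
\]
The maximum of $\Phi$ on $\Sigma$ is attained at a point $a^*$ with positive coordinates, and $\nabla\Phi(a^*)=\lambda\mu$ for some $\lambda>0$. By \eqref{fail} we have $a^*\neq a^0$. Since both points lie in $\Sigma$, they are not proportional. Finally, $\nabla\Phi$ is homogeneous of degree $m-1>0$, so the box $\lambda^{-1/(m-1)}B_{a^*}$ has the same chord measure as $B_{a^0}$.
\end{proof}

\end{document}
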